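\documentclass[11pt,a4paper]{article}

\usepackage{fullpage}
\usepackage[english]{babel}
\usepackage{enumitem}
\usepackage[fleqn]{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\setlist[enumerate]{label=(\roman*), itemsep=0pt}
\setlist[itemize]{itemsep=0pt}

\def\P{\ensuremath{\mathrm{P}}}
\def\NP{\ensuremath{\mathrm{NP}}}
\def\coNP{\ensuremath{\mathrm{coNP}}}
\def\FP{\ensuremath{\mathrm{FP}}}
\def\BPP{\ensuremath{\mathrm{BPP}}}
\def\SZK{\ensuremath{\mathrm{SZK}}}
\def\NPcoNP{\ensuremath{\mathrm{NP}\cap\mathrm{coNP}}}
\def\hIO{\ensuremath{\mathsf{IO}}}
\def\hIOu{\ensuremath{\mathsf{IO}_{\mathsf{u}}}}
\def\hCRH{\ensuremath{\mathsf{CRH}}}
\def\hSZK{\ensuremath{\mathsf{SZK}}}
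\def\hNPcoNP{\ensuremath{\mathsf{NPcoNP}}}
\DeclareMathOperator{\Obf}{Obf}
\DeclareMathOperator{\Eval}{Eval}
\DeclareMathOperator{\Code}{Code}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\real}{real}
\DeclareMathOperator{\ideal}{ideal}
\DeclareMathOperator{\ans}{ans}
\DeclareMathOperator{\dom}{dom}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\cC}{\mathcal{C}}

\title{Oracles with Indistinguishability Obfuscation, but no Collision\\ Resistance and no Hardness in SZK or $\mathrm{NP}\cap\mathrm{coNP}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle

\begin{abstract}
We construct two oracles relative to which there are subexponentially secure one-way functions and subexponentially secure indistinguishability obfuscation for \emph{all} oracle circuits.
Relative to the first one, $\P=\NPcoNP$.
Relative to the second one, $\P=\SZK$ and a collision of every compressing circuit can be found in polynomial time.
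Security holds at all sufficiently large lengths, against nonuniform adversaries in the first case and against uniform adversaries in the second.

The barriers of Asharov and Segev and of Bitansky, Degwekar, and Vaikuntanathan do not apply to constructions in which an obfuscated program uses the obfuscator again.
Our oracles remove this restriction.
Hence no relativizable proof obtains collision-resistant hashing, fully homomorphic encryption, or hard problems in $\SZK$ or $\NPcoNP$ from obfuscation and one-way functions.
\end{abstract}

\section{Introduction}

Together with one-way functions, indistinguishability obfuscation \cite{BGI12,JLS21} yields a large part of cryptography.
A few basic forms of hardness have resisted all attempts to derive them in this way.
We state the assumption and three such targets as hypotheses.
\begin{eqnarray*}
    \hIO: && \mbox{there exist subexponentially secure one-way functions and}\\
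          && \mbox{subexponentially secure indistinguishability obfuscators \ \cite{BGI12}}\\
    \hNPcoNP: && \mbox{$\P\neq\NPcoNP$ \ \cite{Bra79}}\\
    \hCRH: && \mbox{there exist collision-resistant hash functions \ \cite{Dam87}}\\
    \hSZK: && \mbox{$\SZK\not\subseteq\BPP$ \ \cite{Ost91,SV03}}
\end{eqnarray*}
We write $\hIOu$ for the variant of $\hIO$ in which the adversaries are uniform.

It is known that $\hIO$ gives public-key encryption \cite{SW14} and hard instances of the Nash equilibrium problem \cite{BPR15}.
One-way permutations give $\hNPcoNP$ \cite{Bra79}, and two-message private information retrieval gives $\hCRH$ \cite{IKO05}, as does fully homomorphic encryption.
So one would like to know whether $\hIO$ implies any of the other three hypotheses, or at least whether the usual techniques can show this.

Asharov and Segev \cite{AS16} gave a negative answer for $\hCRH$, and Bitansky, Degwekar, and Vaikuntanathan \cite{BDV21} for $\hSZK$ and $\hNPcoNP$.
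These results concern fully black-box constructions in a restricted model.
The circuits that can be obfuscated have gates for a one-way function, but they have no gates for the obfuscator or for the evaluation of obfuscated programs.
This excludes \emph{self-obfuscation}, a technique that is used, for instance, in the obfuscation of Turing machines \cite{KLW15}.
In particular, the oracles in \cite{AS16,BDV21} are not shown to satisfy $\hIO$ in the relativized sense, where circuits may query the entire oracle.
This leaves the question of whether $\hIO$ implies one of the three hypotheses by a relativizable proof.

\paragraph{Our Contribution.}
We answer this question negatively for all three hypotheses.
\begin{enumerate}
    \item There is an oracle $O_1$ relative to which $\hIO$ holds and $\P=\NPcoNP$ (Theorem~\ref{thm:first}).
    \item There is an oracle $O_2$ relative to which $\hIOu$ holds, $\P=\SZK$, and collisions and multi-collisions can be found in deterministic polynomial time (Theorem~\ref{thm:second}).
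\end{enumerate}
In both cases the obfuscator is perfectly correct and accepts circuits with arbitrary oracle gates, so it can be nested to any depth.
The collapses hold in the worst case, and security holds at all but finitely many lengths.
Corollary~\ref{cor:properties} lists further properties.

Our starting point is the construction by Ehrmanntraut, Egidy, and Gla\ss er \cite{EEG22} of an oracle with $\P=\NPcoNP$ and without complete sets for several promise classes.
They either destroy a potential $\NPcoNP$-pair or encode its answers into the oracle.
The encoded computations may read other code words.
However, each code word is much longer than its computation, and so the set of words on which it depends transitively remains small.
We use this idea for $\NPcoNP$-pairs, and we also apply it to obfuscated programs and to collisions.

Two more steps are needed.
For $O_1$, a pair must be destroyed without losing security at even one length.
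We therefore only admit partial oracles that are far from all insecure ones, where the required distance depends on the length and grows during the construction.
For $O_2$, an answer of the collision finder depends on exponentially many shorter answers, and some of its random choices reveal whether a given obfuscation exists.
We build a reference oracle from which these choices are removed, and which predicts each single answer of the actual oracle.

\paragraph{Open questions.}
Three questions remain.
\begin{enumerate}
    \item Does the statement on $O_2$ hold with $\hIO$ in place of $\hIOu$?
    \item Is there one oracle with the collapses of both $O_1$ and $O_2$?
    \item Is there an oracle with one-way functions and $\mathrm{TFNP}=\FP$? See \cite{FGH24} for partial results.
\end{enumerate}

\paragraph{Background on cryptography and structured hardness.}
Simon \cite{Sim98} separated collision resistance from one-way permutations by an oracle that samples random collisions, also for circuits that call this oracle.
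Our collision finder is a variant of his.
Bitansky and Degwekar \cite{BD19} reproved the results of Simon and of Asharov and Segev by coupling arguments, and Lemma~\ref{lemma:sampler} is a coupling of this kind.
Modeling an obfuscator by random labels and an evaluation oracle is due to Asharov and Segev \cite{AS16}.
Garg, Mahmoody, and Mohammed \cite{GMM17} use oracles with self-referential gates in a different direction, namely to rule out constructions \emph{of} obfuscators.

Blum and Impagliazzo \cite{BI87} and Impagliazzo and Naor \cite{IN88} relate $\NPcoNP$ to decision trees.
Fortnow and Rogers \cite{FR02} obtain $\P=\NPcoNP$ together with worst-case one-way functions.
The observation that $\NPcoNP$-computations are insensitive to changing the obfuscator at a random point is from \cite{BDV21}; see also Asharov, Rosen, and Segev \cite{ARS16}.
These two papers consider machines that are complementary for all oracles of the relevant form.
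For $\P=\NPcoNP$ one also has to handle machines that are complementary only for the oracle at hand.
This is a real difference, since $\P\neq\NPcoNP$ relative to a random oracle \cite{Ist26}.
Our bound for nonuniform adversaries is a counting argument in the tradition of Gennaro and Trevisan \cite{GT00}, with a random subset of inputs as in \cite{DTT10}.

Section~\ref{sec:prelim} fixes the notation.
Section~\ref{sec:construction} describes the part shared by both oracles, then constructs $O_1$ and $O_2$, and finally derives their properties.

\section{Preliminaries}\label{sec:prelim}

Let $\Sigma=\{0,1\}$.
Unless stated otherwise, random choices are uniform and independent.
Let $M_1,M_2,\dots$ be a standard enumeration of nondeterministic polynomial-time oracle machines, where $M_a$ runs in time $p_a(m)\coloneqq m^a+a$ relative to every oracle.
For a circuit $C$ with oracle gates, $C^O$ is the function that it computes relative to $O$.

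An \emph{obfuscator} relative to $O$ is a probabilistic polynomial-time oracle machine that maps $(1^\lambda,C)$ to an oracle circuit $\tilde C$ with $\tilde C^O=C^O$.
An attacker with parameters $\lambda,m$ outputs oracle circuits $C_0,C_1$ that have encodings of length $m$ and the same numbers of inputs and outputs.
It then receives an obfuscation of $C_b$ and outputs a bit.
Its \emph{advantage} is the absolute difference, between $b=0$ and $b=1$, of the probability that $C_0^O=C_1^O$ and the output is $1$.

We say that $\hIO$ holds relative to $O$ if there are an obfuscator, a function $f\in\FP^O$, and $\varepsilon>0$ such that the following holds for all sufficiently large $\lambda$ and all $m$.
Each probabilistic attacker with oracle $O$, running time $2^{\lambda^\varepsilon}$, and $2^{\lambda^\varepsilon}$ bits of advice has advantage at most $2^{-\lambda^\varepsilon}$, and it inverts $f$ on a random input of length $\lambda$ with probability at most $2^{-\lambda^\varepsilon}$.
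The advice may depend on $O$.
In $\hIOu$ there is no advice, and the lower bound on $\lambda$ may depend on the attacker.

Sahai and Vadhan \cite{SV03} show that each problem in $\SZK$ is polynomial-time many-one reducible to the following promise problem \emph{Statistical Difference}: given two circuits, decide whether their output distributions have statistical distance at least $2/3$ or at most $1/3$.
The proof is relativizable, where the circuits get oracle gates.

We use Hoeffding's inequality \cite{Hoe63}.
If $X$ is a sum of at most $N$ independent variables, each ranging over an interval of length $1$, then $\Pr[X-\E X\geq x]\leq\exp(-2x^2/N)$ for $x>0$.
The same bound holds for the sum of at most $N$ samples drawn without replacement from a finite population of values in $[0,1]$.

The oracles are divided into \emph{levels}. Define
\[ n_i\coloneqq 2^{2^i},\qquad d_i\coloneqq n_{i-1}=\sqrt{n_i},\qquad J(i)\coloneqq 2^{i-2},\qquad T_i\coloneqq n_{J(i)}=2^{n_i^{1/4}}. \]
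We only use levels $i\geq i_0$, where $i_0\geq 4$ is a constant so large that all numerical estimates below hold.
Note that $J$ is strictly increasing and $J(i)\geq i$.

Level $i$ consists of \emph{cells}, each having an address and a value.
Each bit of each value is represented by one word of length $5n_i$, which encodes the address and the position of the bit.
The oracle contains this word if and only if the bit is $1$, and it contains no other words.

Let $\cC_i\coloneqq\Sigma^{d_i}$.
We read each $C\in\cC_i$ as the padded encoding of an oracle circuit with at most $d_i$ inputs, outputs, and gates, each of fan-in at most $d_i$.
Each circuit with an encoding of length at most $d_i$ occurs in $\cC_i$.
By ignoring surplus inputs and padding the output with zeros, we regard $C^O$ as a function $\Sigma^{d_i}\to\Sigma^{d_i}$.

\begin{observation}\label{obs:levels}
    \begin{enumerate}
        \item An evaluation of $C\in\cC_i$, or a computation path of length at most $d_i$, reads at most $d_i$ cells, and all of them have level $<i$.
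        \item A computation path of length at most $T_i$ only reads cells of level $\leq J(i)$.
    \end{enumerate}
\end{observation}

We close with a combinatorial statement on sampling collisions.
A \emph{seed} $\omega$ of dimension $d$ consists of a word $y_1\in\Sigma^d$ and linear orders $\prec_2,\dots,\prec_d$ on $\Sigma^d$.
For a function $F$ on $\Sigma^d$, let $\ans(F,\omega)\coloneqq(y_1,\dots,y_d)$, where $y_k$ for $k\geq2$ is the $\prec_k$-least element of $F^{-1}(F(y_1))$.
For a random seed, $y_1$ is uniform, and given $y_1$, the words $y_2,\dots,y_d$ are independent and uniform in $F^{-1}(F(y_1))$.

\begin{lemma}\label{lemma:sampler}
    If $F$ and $G$ differ on a fraction $\eta$ of $\Sigma^d$, then $\Pr_\omega[\ans(F,\omega)\neq\ans(G,\omega)]\leq 2d\eta$.
\end{lemma}
\begin{proof}
    Let $X_v\coloneqq F^{-1}(v)$ and $Y_v\coloneqq G^{-1}(v)$.
    We have $F(y_1)\neq G(y_1)$ with probability $\eta$.
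    If $y_1\in X_v\cap Y_v$, then the $\prec_k$-least elements of $X_v$ and $Y_v$ differ with probability $|X_v\triangle Y_v|/|X_v\cup Y_v|$.
    So for each $k\geq 2$, the probability that $F(y_1)=G(y_1)$ and the $k$-th components differ is at most $2^{-d}\sum_v|X_v\triangle Y_v|=2\eta$.
    The total is at most $\eta+2(d-1)\eta$.
\end{proof}

\section{Oracle Construction}\label{sec:construction}

\paragraph{Preview of the construction.}
\begin{enumerate}[label=\arabic*.]
    \item Work towards $\hIO$: Level $i$ maps each circuit in $\cC_i$ to labels and evaluates these labels.
    Since the circuits only read lower levels, this is well-defined whatever these levels contain.
    Security is split into two conditions S1 and S2, and S2 follows from a symmetry.
    \item Work towards $\P=\NPcoNP$: For each pair $M_a,M_b$, we look for a valid extension relative to which the machines are not complementary.
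    If there is none, we encode $L(M_a)$.
    Validity ensures that the encoded pairs stay complementary when one label is changed, and from this we obtain S1.
    \item Work towards $\neg\hCRH$ and $\neg\hSZK$: In the second oracle, we replace the code words by random collisions of all circuits.
    Here S1 follows by predicting the oracle level by level.
\end{enumerate}

\subsection{The obfuscator}

A \emph{base} $B$ specifies for each level $i$ a function $h_i\colon\cC_i\times\Sigma^{n_i}\to\Sigma^{2n_i}$ and a permutation $\pi_i$ of $\cC_i\times\Sigma^{2n_i}$.
We call the elements of $\cC_i\times\Sigma^{2n_i}$ \emph{labels} and the arguments of $h_i$ \emph{entries}.
The base itself cannot be queried.
Both oracles have the following cells at level $i$, for all $C\in\cC_i$, $r\in\Sigma^{n_i}$, $x\in\Sigma^{d_i}$, and all labels $\ell$:
\begin{gather*}
    \Obf_i(C,r)\coloneqq\pi_i(C,h_i(C,r)),\\
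    \Eval_i(\ell,x)\coloneqq C_\ell^O(x),\quad\text{where $C_\ell$ is the first component of $\pi_i^{-1}(\ell)$.}
\end{gather*}
Each oracle has one further kind of cells.
At level $i$, these will be determined by the cells of lower levels and by choices other than the base.
Hence the oracle $O$ is defined by induction on the level, and it depends on $(h_i,\pi_i)$ only through the values of $\Obf_i$ and $\Eval_i$.

An \emph{adversary} for level $i$ is a probabilistic oracle program whose length and running time are at most $T_i$.
It outputs $C_0,C_1\in\cC_i$, receives a label, and outputs a bit.
It is \emph{short} if its length is at most $d_i$.
An adversary together with a fixed sequence of $T_i$ coins is a \emph{strategy}, so there are at most $2^{2T_i+1}$ strategies.
For a strategy $\sigma$, let $D_\sigma(\ell)$ be its final output on the label $\ell$.
Let $\chi_\sigma\coloneqq1$ if its circuits satisfy $C_0^O=C_1^O$, and $\chi_\sigma\coloneqq 0$ otherwise.
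For $C\in\cC_i$ define
\[ \real_\sigma(C)\coloneqq\E_{r\in\Sigma^{n_i}}D_\sigma(\Obf_i(C,r)),\qquad \ideal_\sigma(C)\coloneqq\E_{u\in\Sigma^{2n_i}}D_\sigma(\pi_i(C,u)). \]
Level $i$ is \emph{secure} against an adversary if the following holds.
\begin{enumerate}
    \item[S1] $\bigl|\E_\sigma[\chi_\sigma\cdot(\real_\sigma(C_b)-\ideal_\sigma(C_b))]\bigr|\leq 1/T_i$ for $b\in\{0,1\}$, where $\sigma$ is the adversary with random coins.\\
    (Meaning: an obfuscation of $C_b$ looks like an arbitrary label of $C_b$.)
    \item[S2] $|\ideal_\sigma(C_0)-\ideal_\sigma(C_1)|\leq 1/T_i$ for all strategies $\sigma$ for level $i$ with $\chi_\sigma=1$.\\
    (Meaning: arbitrary labels of equivalent circuits look alike.)
\end{enumerate}

\begin{lemma}\label{lemma:secure}
    If almost all levels are secure against all adversaries, then $\hIO$ holds relative to $O$.
    If almost all levels are secure against all short adversaries, then $\hIOu$ holds relative to $O$.
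\end{lemma}
\begin{proof}
    Given $1^\lambda$ and a circuit with an encoding of length $m$, the obfuscator takes the least level $i$ with $d_i\geq\max(\lambda,m)$ and pads the circuit to $C\in\cC_i$.
    It queries $\ell=\Obf_i(C,r)$ for a random $r$ and outputs a circuit that computes $x\mapsto\Eval_i(\ell,x)$, restricted to the original inputs and outputs.
    This is correct for all $r$.
    It takes polynomial time, since $n_i\leq\max(\lambda,m)^4+O(1)$.
    We have $T_i\geq2^{\sqrt\lambda}$, and by S1 and S2, each adversary against which level $i$ is secure has advantage at most $3/T_i$.

    For $n_i\leq|x|<n_{i+1}$, let $f(x)\coloneqq\Obf_i(0^{d_i},r)$, where $r$ is the prefix of $x$ of length $n_i$.
    Here $T_i\geq2^{|x|^{1/8}}$.
    An inverter gives an adversary that outputs $C_0=C_1=0^{d_i}$ and accepts a label if and only if the inverter finds a preimage of it.
    For this adversary, $\ideal_\sigma(C_0)\leq2^{-n_i}$.
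    By S1, the inverter succeeds with probability at most $1/T_i+2^{-n_i}$.

    For $\varepsilon=1/10$ and large $\lambda$, the attackers from Section~\ref{sec:prelim} yield adversaries in both cases.
    Without advice, the program consists of a fixed machine and $O(\log n_i)$ bits for the parameters, so it is short.
\end{proof}

\begin{lemma}\label{lemma:symmetry}
    Fix all choices except $(h_i,\pi_i)$, and choose this pair at random.
    Then S2 fails at level $i$ with probability at most $2^{-2^{n_i}}$.
\end{lemma}
\begin{proof}
    Write $n=n_i$ and $T=T_i$.
    We condition on the values of $\Obf_i$ and $\Eval_i$, which determines $O$.
    Fix a strategy $\sigma$ with $\chi_\sigma=1$.
    Then $C_0$, $C_1$, and $D_\sigma$ are determined as well.

    Let $K$ be the set of labels $\ell$ outside the image of $\Obf_i$ with $\Eval_i(\ell,\cdot)=C_0^O$.
    Let $K_b$ be the set of labels $\pi_i(C_b,u)$ outside the image of $\Obf_i$.
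    Then $K_b\subseteq K$.
    The size of $K_b$ is $2^{2n}$ minus the size of the image of $\Obf_i(C_b,\cdot)$, so it is determined by the conditioning and at least $2^{2n}-2^n$.

    Composing $\pi_i$ with a permutation of $K$ changes neither $\Obf_i$ nor $\Eval_i$.
    Hence $K_b$ is a uniformly random subset of $K$ of the given size.
    By Hoeffding's inequality, the averages of $D_\sigma$ over $K_b$ and over $K$ differ by more than $1/(4T)$ with probability at most $2\exp(-2^{2n}/(16T^2))$.
    Moreover, $\ideal_\sigma(C_b)$ differs from the average over $K_b$ by at most $2^{-n}\leq1/(4T)$.
    So S2 fails with probability at most $2^{2T+1}\cdot4\exp(-2^{2n}/(16T^2))\leq2^{-2^n}$.
\end{proof}

\subsection{The first oracle}

A word $x$ is \emph{$j$-small} for $(a,b)$ if $p_a(|x|),p_b(|x|)\leq d_j$.
A \emph{schedule} $t$ assigns to each level $j$ a set $t_j\subseteq\{1,\dots,j\}^2$.
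Given a base $B$ and a schedule $t$, the oracle $O=O(B,t)$ has the cells $\Obf_j$ and $\Eval_j$, and for all $a,b\leq j$ and all $j$-small $x$ the cell
\[ \Code_j(a,b,x)\coloneqq\begin{cases}1&\text{if $(a,b)\in t_j$ and $M_a^O(x)$ accepts,}\\0&\text{otherwise.}\end{cases} \]
A pair $(a,b)$ \emph{fails at level $j$} relative to $(B,t)$ if there is a $j$-small $x$ such that $M_a^O(x)$ and $M_b^O(x)$ both accept or both reject.
By Observation~\ref{obs:levels}(i), this only depends on the levels $<j$.
We call $(B,t)$ \emph{sound up to $k$} if for all $j\leq k$, no pair in $t_j$ fails at level $j$.

We first show that in a sound oracle each cell depends on few entries.
Fix $t$ and all $\pi_j$, and let $g$ be a partial assignment to the entries of all levels.
By induction on the level, we define when $g$ \emph{derives} a value for a cell.
A computation path is \emph{derived} if each answer to a query on a cell agrees with a value that $g$ derives for this cell, and all other queries are answered negatively.
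\begin{enumerate}[label=(\arabic*)]
    \item If $(C,r)\in\dom(g)$, then $g$ derives $\pi_j(C,g(C,r))$ for $\Obf_j(C,r)$.
    \item If $C_\ell(x)$ has a derived evaluation with output $v$, then $g$ derives $v$ for $\Eval_j(\ell,x)$.
    \item If $(a,b)\notin t_j$, then $g$ derives $0$ for $\Code_j(a,b,x)$.
    If $(a,b)\in t_j$, then $g$ derives $1$ if $M_a(x)$ has a derived accepting path, and $g$ derives $0$ if $M_b(x)$ has a derived accepting path.
\end{enumerate}
Anything that $g$ derives is also derived by each extension of $g$.
We write $g\subseteq B$ if $g$ agrees with the functions $h_j$ of $B$.
The next lemma is our version of the bound on transitive dependencies in \cite{EEG22}.

\begin{lemma}\label{lemma:closure}
    Let $(B,t)$ be sound up to $k$, and let $q$ be a cell of level $j\leq k$.
    \begin{enumerate}
        \item If $g\subseteq B$ derives $v$ for $q$, then $q$ has the value $v$ in $O(B,t)$.
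        \item There is a $g\subseteq B$ with $|\dom(g)|\leq n_j$ that derives the value of $q$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    We use induction on $j$.

    To (i): By induction, each derived path in (2) or (3) is an actual path relative to $O(B,t)$.
    This settles all cases except the one where $0$ is derived from an accepting path of $M_b(x)$.
    There, $M_a(x)$ rejects by soundness.

    To (ii): For $\Obf_j$, one entry suffices, and for $\Code_j(a,b,x)$ with $(a,b)\notin t_j$, none is needed.
    Otherwise take the actual evaluation of $C_\ell(x)$, or an accepting path of $M_a(x)$ or $M_b(x)$, which exists by soundness.
    It reads at most $d_j$ cells of lower levels.
    By induction, each of them needs at most $n_{j-1}=d_j$ entries, and $d_j^2=n_j$.
\end{proof}

Let $\Bad_i$ be the set of bases $B$ for which there is a schedule $t$ such that, relative to $O(B,t)$, one of the following holds.
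\begin{enumerate}[label=(\alph*)]
    \item S2 fails at level $i$.
    \item There are a strategy $\sigma$ for level $i$ and $C\in\cC_i$ with $|\real_\sigma(C)-\ideal_\sigma(C)|>1/T_i$, although $(B',t)$ is sound up to $J(i)$ for each $B'$ that arises from $B$ by changing at most one entry of $h_i$.
\end{enumerate}
Membership in $\Bad_i$ only depends on the levels $\leq J(i)$.

\begin{lemma}\label{lemma:bad}
    Fix all components of $B$ except $(h_i,\pi_i)$, and choose this pair at random.
    Then $\Pr[B\in\Bad_i]\leq2^{-2^{n_i/2}}$.
\end{lemma}
\begin{proof}
    Write $n=n_i$, $N=2^n$, $T=T_i$, $J=J(i)$, $\varepsilon=1/T$, and $\gamma=1/(4T^3)$.
    At most $2^{J^3}$ schedules are relevant.
    So by Lemma~\ref{lemma:symmetry}, (a) has probability at most $2^{J^3}2^{-N}$.

    For (b), fix $t$, $\sigma$, $C$, and $v\in\{0,1\}$.
    Also fix the entire base except for the function $h\coloneqq h_i(C,\cdot)$.
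    Write $D(u)\coloneqq1$ if $\sigma$ outputs $v$ on the label $\pi_i(C,u)$ relative to $O(B,t)$, and $D(u)\coloneqq0$ otherwise.
    Call $h$ \emph{exceptional} if the soundness condition in (b) holds and
    \begin{equation}\label{eq:gap} \E_r D(h(r))>\E_u D(u)+\varepsilon. \tag{$\ast$}\end{equation}
    If (b) holds, then $h$ is exceptional for some choice of $t,\sigma,C,v$.

    For $R\subseteq\Sigma^n$, $r\in R$, and $u\in\Sigma^{2n}$, consider the partial assignment that agrees with $B$ outside $\{C\}\times R$, maps $(C,r)$ to $u$, and is undefined on the rest of $\{C\}\times R$.
    Let $P_{R,r}(u)\coloneqq1$ if it derives a run of $\sigma$ on the label $\pi_i(C,u)$ with output $v$, and $P_{R,r}(u)\coloneqq0$ otherwise.
    Define
    \[ X(h,R)\coloneqq\sum_{r\in R}\bigl(P_{R,r}(h(r))-\E_uP_{R,r}(u)\bigr). \]
    The functions $P_{R,r}$ do not depend on the values of $h$ on $R$.
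    Given the other values of $h$, the summands are therefore independent and have mean $0$.
    So for each fixed $R$,
    \begin{equation}\label{eq:tail} \Pr_h[X(h,R)\geq\gamma\varepsilon N/4]\leq\exp(-\gamma^2\varepsilon^2N/8). \tag{${\ast}{\ast}$}\end{equation}

    Now let $h$ be exceptional, and let $R$ contain each word independently with probability $\gamma$.
    By Lemma~\ref{lemma:closure}(ii) and Observation~\ref{obs:levels}(ii), for each $u$ there is a $g_u\subseteq B$ with at most $Tn_J=T^2$ entries that derives the actual run of $\sigma$ on $\pi_i(C,u)$.

    Suppose that $D(h(r))=1$, that $r\in R$, and that $\dom(g_{h(r)})$ contains no $(C,r')$ with $r'\in R\setminus\{r\}$.
    Then $P_{R,r}(h(r))=1$.
    Hence
    \[ \E_R\sum_{r\in R}P_{R,r}(h(r))\geq\gamma(1-\gamma T^2)\,N\,\E_rD(h(r)). \]

    Next suppose that $P_{R,r}(u)=1$ and $(C,r)\notin\dom(g_u)$.
    Let $B'$ arise from $B$ by changing $h(r)$ to $u$.
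    Both $g_u$ and the partial assignment defining $P_{R,r}(u)$ are contained in $B'$, and $(B',t)$ is sound up to $J$.
    By Lemma~\ref{lemma:closure}(i), the two derived runs are both the actual run relative to $O(B',t)$.
    So $D(u)=1$.
    For each $u$, at most $T^2$ words $r$ satisfy $(C,r)\in\dom(g_u)$.
    Hence
    \[ \E_R\sum_{r\in R}\E_uP_{R,r}(u)\leq\gamma\,(N\,\E_uD(u)+T^2). \]

    With \eqref{eq:gap} we obtain $\E_RX(h,R)\geq\gamma N(\varepsilon-\gamma T^2-T^2/N)\geq\gamma\varepsilon N/2$.
    As $X(h,R)\leq N$, it follows that $\Pr_R[X(h,R)\geq\gamma\varepsilon N/4]\geq\gamma\varepsilon/4$.
    Comparing this with \eqref{eq:tail} shows
    \[ \Pr_h[\text{$h$ is exceptional}]\leq\frac{4}{\gamma\varepsilon}\exp(-\gamma^2\varepsilon^2N/8)=16T^4\exp\bigl(-N/(128T^8)\bigr). \]
    There are at most $2^{J^3}\cdot2^{2T+1}\cdot2^{d_i}\cdot2$ choices for $t,\sigma,C,v$.
    Since $T=2^{n^{1/4}}$, the union bound proves the lemma.
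\end{proof}

We now specify the requirements that are maintained during the construction.
A \emph{partial base} $w$ of height $k$ specifies $(h_j,\pi_j)$ for the levels $j\leq k$.
A \emph{margin} is a function $c$ from the levels to $\mathbb N$ with $c(l)\leq l$ for all $l$.
For a level $l$ and $j\geq0$, let
\[ \rho_c(l,j)\coloneqq\begin{cases}(J(l)+1-j)^{c(l)}&\text{if $j\leq J(l)$,}\\0&\text{otherwise.}\end{cases} \]
For a partial or total base $w$, let $N_c^j(w)$ be the set of bases of the same height that arise from $w$ by changing, for each level $l$, at most $\rho_c(l,j)$ entries of $h_l$.

\begin{observation}\label{obs:margins}
    \begin{enumerate}
        \item $\rho_c(l,j)$ is nondecreasing in $c(l)$ and nonincreasing in $j$, and $\rho_c(l,0)\leq2^{l^2}\leq n_l$.
        \item If $c'(l)<c(l)$ and $j'<j$, then $\rho_c(l,j)+\rho_{c'}(l,j')\leq\rho_c(l,j')$.
    \end{enumerate}
\end{observation}
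Statement (ii) is clear for $j>J(l)$.
Otherwise it follows from (i) and the inequality $m^e+(m+1)^{e-1}\leq(m+1)^e$ for $m,e\geq1$.

For a partial base $w$, define
\[ \Phi_c(w)\coloneqq\sum_{i\geq i_0}\Pr[N_c^0(B)\cap\Bad_i\neq\emptyset], \]
where $B$ is a random total base that extends $w$.

\begin{claim}\label{claim:potential}
    If $w$ has height $k<i$, then for each margin $c$, the $i$-th term of $\Phi_c(w)$ is at most $2^{-i}$.
\end{claim}
\begin{proof}
    Write $T=T_i$ and $J=J(i)$.
    On the levels $\leq J$, each element of $N_c^0(B)$ arises from $B$ by adding, bitwise modulo $2$, a pattern that is nonzero on at most $JT$ entries.
    Each such entry and its value can be described with $4T$ bits, so there are at most $2^{T^3}$ patterns.
    After adding a fixed pattern, $(h_i,\pi_i)$ is still uniform and independent of the other components.
    By Lemma~\ref{lemma:bad}, the term is at most $2^{T^3}2^{-2^{n_i/2}}\leq2^{-i}$.
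\end{proof}

Let $w$ be a partial base of height $k$, and let $t$ be a schedule for the levels $\leq k$.
The pair $(w,t)$ is called \emph{$c$-valid} if it satisfies the following requirements.
\begin{enumerate}
    \item[V1] For all levels $j\leq k$ and all $w'\in N_c^j(w)$, no pair in $t_j$ fails at level $j$ relative to $(w',t)$.\\
    (Meaning: the encoded pairs remain complementary under all changes that matter for security, with room to spare.)
    \item[V2] $\Phi_c(w)<1$.\\
    (Meaning: $w$ can be extended to a base that is far from all sets $\Bad_i$.)
\end{enumerate}
A \emph{commitment} is a triple $(a,b,j_0)$.
The schedule $t$ \emph{obeys} it if $(a,b)\in t_j$ for all $j\geq j_0$ for which $t_j$ is defined.

\paragraph{Oracle construction.}
We enumerate tasks $\tau_{a,b}$ for all $a,b\geq1$ and treat one of them in each stage.
Stage $s$ starts with a margin $c_s$, a finite set $A_s$ of commitments, and a $c_s$-valid pair $(w_s,t^s)$ of height $k_s$ that obeys $A_s$.
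At the beginning, $c_0=0$, and $A_0$, $w_0$, and $t^0$ are empty, with $k_0=i_0-1$.
This is valid by Claim~\ref{claim:potential}.
\medskip

\textbf{Task} $\tau_{a,b}$:
Suppose that there is a $c_s$-valid $(w,t)$ of some height $k$ that extends $(w_s,t^s)$, obeys $A_s$, and relative to which $(a,b)$ fails at level $k+1$.
Then choose such a $(w,t)$, and let $c_{s+1}\coloneqq c_s$ and $A_{s+1}\coloneqq A_s$.

Otherwise, let $(w,t)\coloneqq(w_s,t^s)$.
Choose $l_s>\max(k_s,a,b)$ larger than all numbers $l_{s'}$ chosen before, and let $c_{s+1}$ arise from $c_s$ by adding $1$ at all levels $\geq l_s$.
We take $l_s$ so large that $(w,t)$ is $c_{s+1}$-valid.
Let $A_{s+1}\coloneqq A_s\cup\{(a,b,J(l_s))\}$.

In both cases, extend $(w,t)$ by one level to a $c_{s+1}$-valid pair $(w_{s+1},t^{s+1})$ that obeys $A_{s+1}$.

(Meaning: destroy the pair if this is possible with the current margin.
If not, enlarge the margin and encode the pair from level $J(l_s)$ on.)
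\medskip

The next lemma shows that these steps can be carried out.

\begin{lemma}\label{lemma:extension}
    In each stage $s$, the number $l_s$ (if required) and the pair $(w_{s+1},t^{s+1})$ exist.
\end{lemma}
\begin{proof}
    We start with $l_s$.
    The function $c_{s+1}$ is a margin, since the numbers $l_{s'}$ are pairwise distinct and positive.
    Raising the margin at levels $>k_s$ does not affect V1.
    In V2, it only affects terms with $J(i)\geq l_s$.
    For $l_s>J(k_s)$, these terms have $i>k_s$, and by Claim~\ref{claim:potential}, their sum tends to $0$ as $l_s$ grows.
    So V2 holds for all large $l_s$.

    Now let $c\coloneqq c_{s+1}$, and let $k$ be the height of $(w,t)$.
    This pair is $c$-valid and obeys $A_{s+1}$.
    Let $t_{k+1}$ consist of the pairs $(a,b)$ that have a commitment $(a,b,j_0)\in A_{s+1}$ with $j_0\leq k+1$.
    The value $\Phi_c(w)$ is the average of $\Phi_c$ over the extensions of $w$ by one level, so one of these extensions satisfies V2.
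    For $j\leq k$, the new level does not affect V1.
    It remains to show that no $(a,b)\in t_{k+1}$ fails at level $k+1$ relative to $(w',t)$ for $w'\in N_c^{k+1}(w)$.

    Let $\hat s\leq s$ be the stage that treated $\tau_{a,b}$, and write $\hat c=c_{\hat s}$ and $\hat l=l_{\hat s}$.
    Then $J(\hat l)\leq k+1$.
    If $w'$ and $w$ differ at level $l$, then $J(l)\geq k+1$, and hence $l\geq\hat l>k_{\hat s}$.
    So $(w',t)$ extends $(w_{\hat s},t^{\hat s})$, and it obeys $A_{\hat s}$.

    We have $\hat c\leq c$ everywhere, and $\hat c(l)<c(l)$ for $l\geq\hat l$.
    By Observation~\ref{obs:margins},
    \[ N_{\hat c}^{j}(w')\subseteq N_c^{j}(w)\quad\text{for all $0\leq j\leq k$.} \]
    This gives V1 for $(w',t)$ and $\hat c$.
    The inclusion for $j=0$ persists if the same higher levels are appended to $w'$ and $w$, and so $\Phi_{\hat c}(w')\leq\Phi_c(w)<1$.
    Thus $(w',t)$ is $\hat c$-valid.

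    If $(a,b)$ failed at level $k+1$ relative to $(w',t)$, then stage $\hat s$ would have been in the first case and would not have made a commitment.
    This proves V1 for $j=k+1$.
\end{proof}

The heights increase in each stage.
Let $B$ and $t$ be the unions of the $w_s$ and the $t^s$, and let $O_1\coloneqq O(B,t)$.

\begin{theorem}\label{thm:first}
    Relative to $O_1$, the hypothesis $\hIO$ holds and $\P=\NPcoNP$.
\end{theorem}
\begin{proof}
    Fix a level $i$ and a stage $s$ with $k_s\geq J(i)$.
    The $i$-th term of $\Phi_{c_s}(w_s)$ is $0$ or $1$, so by V2 it is $0$.
    Hence $B\notin\Bad_i$, and in particular S2 holds.
    For $j\leq J(i)$ we have $\rho_{c_s}(i,j)\geq1$.
    So by V1, the soundness condition in (b) is satisfied.
    It follows that $|\real_\sigma(C)-\ideal_\sigma(C)|\leq1/T_i$ for all $\sigma$ and $C$, which implies S1 for all adversaries.
    Lemma~\ref{lemma:secure} gives $\hIO$.

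    Let $L\in\NP^{O_1}\cap\coNP^{O_1}$, and choose $a,b$ such that $M_a$ accepts $L$ and $M_b$ accepts $\overline L$ relative to $O_1$.
    Then $(a,b)$ fails at no level.
    So the task $\tau_{a,b}$ has made a commitment $(a,b,j_0)$.
    On input $x$, compute the least $j\geq j_0$ such that $x$ is $j$-small.
    Then $n_j$ is polynomial in $|x|$, and $x\in L$ if and only if $\Code_j(a,b,x)=1$.
    Hence $L\in\P^{O_1}$.
\end{proof}

\subsection{The second oracle}

Choose a random base.
For each level $j$, each $C\in\cC_j$, and each $z\in\Sigma^{n_j}$, choose a random seed $\omega_{C,z}$ of dimension $d_j$.
The oracle $O$ has the cells $\Obf_j$ and $\Eval_j$, and the cells
\[ \Col_j(C,z)\coloneqq\ans(C^O,\omega_{C,z}). \]
Each of these values has $d_j^2=n_j$ bits.
We first show that the new cells provide the desired algorithms.

\begin{lemma}\label{lemma:collisions}
    With probability $1$, the following holds relative to $O$.
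    \begin{enumerate}
        \item Given a circuit with $m$ inputs and $m'<m$ outputs, a collision can be found in deterministic polynomial time.
        Given also $1^K$ with $2^{m-m'}\geq4K$, so can $K$ distinct inputs with the same image.
        \item Statistical Difference can be solved in deterministic polynomial time.
        \item For almost all $j$ and all $C\in\cC_j$, the first two components of $\Col_j(C,z)$ for a random $z$ are within statistical distance $2^{-d_j}$ of those of $\ans(C^O,\omega)$ for a random $\omega$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Write $d=d_j$ and $n=n_j=d^2$, and fix the levels $<j$.
    For each $C\in\cC_j$, the cells $\Col_j(C,z)$ are independent samples $(y_1,\dots,y_d)$ of $\ans(C^O,\cdot)$.

    Consider the event that $y_1$ and $y_2$ have the same first bit.
    For $1\leq m,K\leq d$, also consider the event $E_{m,K}$ that $y_1,\dots,y_d$ have at least $K$ distinct prefixes of length $m$.
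    Except with probability $2^d(d^2+1)\cdot2\exp(-2n/2500)$, for all $C$ the frequency of each of these events among the first $n$ indices $z$ is within $1/50$ of its probability.
    Likewise, except with probability $2^d\cdot2^{2^{2d}}\cdot2\exp(-2^{n-2d+1})$, for all $C$ the frequency of each set of pairs $(y_1,y_2)$ among all $z$ is within $2^{-d}$ of its probability.
    By the Borel--Cantelli lemma, with probability $1$ both statements hold for almost all $j$.
    This proves (iii).
    The following algorithms use a sufficiently large level of polynomial size and read the first $n$ samples.

    To (i): The prefixes of length $m$ of $y_1$ and $y_2$ coincide with probability at most $2^{m'-m}\leq1/2$.
    So $E_{m,2}$ occurs in one of the samples.
    For the second statement, let $d\geq4K$.
    The image of $y_1$ has fewer than $2K$ preimages in $\Sigma^m$ with probability at most $2K\cdot2^{m'-m}\leq1/2$.
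    Otherwise, as long as fewer than $K$ preimages have appeared, each $y_k$ gives a new one with probability at least $1/2$.
    By Markov's inequality, $E_{m,K}$ then occurs with probability at least $1/2$.
    Hence $\Pr[E_{m,K}]\geq1/4$, and this event occurs in one of the samples.

    To (ii): Given circuits $X_0,X_1$ with output distributions $\mu_0,\mu_1$ at distance $\Delta$, let $C(b,x)\coloneqq X_b(x)$.
    The first bits of $y_1$ and $y_2$ coincide with probability
    \[ \frac12+\frac14\sum_v\frac{(\mu_0(v)-\mu_1(v))^2}{\mu_0(v)+\mu_1(v)}\in\Bigl[\frac12+\frac{\Delta^2}2,\ \frac12+\frac\Delta2\Bigr], \]
    where $v$ ranges over the union of the supports and the lower bound is the Cauchy--Schwarz inequality.
    This is at least $13/18$ for $\Delta\geq2/3$ and at most $12/18$ for $\Delta\leq1/3$.
    An error of $1/50$ is small enough to tell these cases apart.
\end{proof}

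It remains to prove S1.
For the rest of this subsection, fix a level $i$ and write $n=n_i$, $T=T_i$, and $J=J(i)$.

We compare two experiments on one probability space.
Choose $r\in\Sigma^n$ and $u=(u_C)_{C\in\cC_i}$ with $u_C\in\Sigma^{2n}$ at random.
Let $O^0$ be the random oracle defined above.
Let $O^1$ be built from the same base and the same seeds, except that $h_i(C,r)$ is replaced by $u_C$ for all $C\in\cC_i$.
Both oracles, together with their bases, have the same distribution.
The label $\pi_i(C,u_C)$ is a random obfuscation of $C$ with respect to $O^1$, and it is an arbitrary random label of $C$ with respect to $O^0$.

The two oracles differ in many cells of higher levels.
The next lemma says that one table predicts both of them.
For $i\leq j\leq J$, let
\[ \delta_j\coloneqq16T\cdot2^{-n/2^{j-i}}. \]
Then $\delta_j=4\sqrt{T\delta_{j-1}}$ for $j>i$.
As $2^J=n^{1/4}$, we have $\delta_j\leq\delta_J\leq16T\cdot2^{-n^{3/4}}$.

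\begin{lemma}\label{lemma:prediction}
    The two experiments can be coupled with a random variable $Z$ that determines $u$, $\pi_i$, the levels $<i$, and a value $V(q)$ for each cell $q$ of level $\leq J$, such that for $e\in\{0,1\}$ and each such $q$,
    \[ \Pr[O^e(q)\neq V(q)\mid Z]\leq\delta_J. \]
\end{lemma}
\begin{proof}
    For $j=i,\dots,J$, we generate level $j$ together with a variable $Z_j$ for which the statement holds with $j$ in place of $J$.
    Then $Z\coloneqq Z_J$ is as required.

    Let $Z_i$ consist of $u$ and of the base and seeds of $O^0$ up to level $i$.
    Let $V$ agree with $O^0$ on these levels.
    There, $O^1$ can differ from $O^0$ only in the cells $\Obf_i(C,r)$.
    Since $r$ is independent of $Z_i$, each cell is affected with probability at most $2^{-n}\leq\delta_i$.

    Now let $j>i$ and $d=d_j$, and condition on $Z_{j-1}$.
    For $C\in\cC_j$, let $C^V$ be the function computed by $C$ when its queries are answered according to $V$.
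    The evaluation of $C^V(x)$ reads at most $d$ cells, and these are determined by $Z_{j-1}$.
    Hence for all $x$ and $e$,
    \begin{equation}\label{eq:evaluation} \Pr[C^{O^e}(x)\neq C^V(x)\mid Z_{j-1}]\leq d\,\delta_{j-1}. \tag{${\ast}{\ast}{\ast}$}\end{equation}
    For each seed $\omega$ of dimension $d$, define
    \[ f_C(\omega)\coloneqq\sum_{e\in\{0,1\}}\Pr[\ans(C^{O^e},\omega)\neq\ans(C^V,\omega)\mid Z_{j-1}]. \]
    Let $\theta\coloneqq2\sqrt{T\delta_{j-1}}<1$.
    By \eqref{eq:evaluation} and Lemma~\ref{lemma:sampler}, $\E_\omega f_C(\omega)\leq4d^2\delta_{j-1}\leq\theta^2$.
    Call $\omega$ \emph{stable} for $C$ if $f_C(\omega)\leq\theta$.
    By Markov's inequality, the fraction $\beta_C$ of unstable seeds is at most $\theta$.
    Note that stability and $\beta_C$ are determined by $Z_{j-1}$.

    We generate level $j$ as follows, with fresh randomness in each step.
    \begin{enumerate}[label=(\arabic*)]
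        \item Choose $h_j$ and $\pi_j$ at random.
        \item For each $(C,z)$, choose $\omega'_{C,z}$ at random among the seeds that are stable for $C$.
        \item For each $(C,z)$, let $\omega_{C,z}\coloneqq\omega'_{C,z}$ with probability $1-\beta_C$.
        Otherwise choose $\omega_{C,z}$ at random among the seeds that are unstable for $C$.
    \end{enumerate}
    Given everything generated before level $j$, the seeds $\omega_{C,z}$ are uniform and independent, also of $h_j$ and $\pi_j$.
    So $O^0$ and $O^1$, which both use $h_j$, $\pi_j$, and these seeds, have the correct joint distribution.

    Let $Z_j$ consist of $Z_{j-1}$ and the outcomes of (1) and (2), but not of (3).
    Given $Z_{j-1}$, these outcomes are independent of the lower levels of $O^0$ and $O^1$.
    Therefore the bounds for the lower levels, the bound \eqref{eq:evaluation}, and the values $f_C(\omega)$ remain the same when we condition on $Z_j$.

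    We extend $V$ to level $j$.
    On the cells $\Obf_j$, it takes the common value of $O^0$ and $O^1$.
    On $\Eval_j(\ell,x)$, it takes the value $C_\ell^V(x)$.
    By \eqref{eq:evaluation}, this is wrong with probability at most $d\,\delta_{j-1}\leq\delta_j$.
    On $\Col_j(C,z)$, it takes the value $\ans(C^V,\omega'_{C,z})$.
    This is wrong only if $\omega_{C,z}\neq\omega'_{C,z}$ or $\ans(C^{O^e},\omega'_{C,z})\neq\ans(C^V,\omega'_{C,z})$.
    Given $Z_j$, this has probability at most $\beta_C+f_C(\omega'_{C,z})\leq2\theta=\delta_j$.
\end{proof}

\begin{lemma}\label{lemma:uniform}
    With probability at least $1-2^{-i}$, condition S1 holds at level $i$ for all short adversaries.
\end{lemma}
\begin{proof}
    Consider a randomized procedure that knows $u$, $\pi_i$, and the levels $<i$, asks at most $Q$ queries to levels $\leq J$, and outputs a number in $[-1,1]$.
    Run it with the table $V$ from Lemma~\ref{lemma:prediction}.
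    Its queries are then determined by $Z$ and its coins.
    So the run coincides with the run on $O^e$, except with probability $Q\delta_J$.
    Hence its expected outputs relative to $O^0$ and $O^1$ differ by at most $4Q\delta_J$.

    Fix a short adversary and $b\in\{0,1\}$.
    Let
    \[ \Gamma_1\coloneqq\E_\sigma[\chi_\sigma\real_\sigma(C_b)],\qquad\Gamma_0\coloneqq\E_\sigma[\chi_\sigma\ideal_\sigma(C_b)],\qquad\Gamma\coloneqq\Gamma_1-\Gamma_0. \]
    These are functions of the base and the seeds.
    To control the absolute value of $\Gamma$, we multiply by an independent estimate of it, as in \cite{BG11}.

    Our procedure first runs a random strategy $\sigma$ of the adversary and computes $X\coloneqq\chi_\sigma D_\sigma(\pi_i(C_b,u_{C_b}))$.
    This is possible, since $\chi_\sigma$ is determined by $C_0$, $C_1$, and the levels $<i$.
    Then it chooses a fresh strategy $\sigma'$, with circuits $C'_0,C'_1$, and fresh words $r',u'$, and computes
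    \[ Y\coloneqq\chi_{\sigma'}\cdot\bigl(D_{\sigma'}(\Obf_i(C'_b,r'))-D_{\sigma'}(\pi_i(C'_b,u'))\bigr). \]
    It outputs $XY$, and it needs at most $4T$ queries.

    In the experiment with $O^e$, condition on the base and the seeds of $O^e$.
    Then $X$ and $Y$ are independent, and $Y$ has mean $\Gamma$.
    For $e=0$, the tuple $u$ is uniform, so $X$ has mean $\Gamma_0$.
    For $e=1$, the word $r$ is uniform and $u_C=h_i(C,r)$ for all $C$, so $X$ has mean $\Gamma_1$.
    The base and the seeds have the same distribution in both experiments.
    Thus
    \[ \E[\Gamma^2]=\E[\Gamma_1\Gamma]-\E[\Gamma_0\Gamma]\leq16T\delta_J. \]
    By Markov's inequality, $\Pr[|\Gamma|>1/T]\leq16T^3\delta_J\leq256T^4\cdot2^{-n^{3/4}}$.
    There are at most $2^{\sqrt n+2}$ choices for the short adversary and $b$, and $T=2^{n^{1/4}}$.
    The union bound proves the lemma.
\end{proof}

The last union bound is the only place where the adversaries have to be short.

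\begin{theorem}\label{thm:second}
    There is an oracle $O_2$ relative to which $\hIOu$ holds, $\P=\SZK$, and the statements of Lemma~\ref{lemma:collisions} hold.
    In particular, $\hCRH$ and $\hSZK$ fail.
\end{theorem}
\begin{proof}
    By Lemmas~\ref{lemma:symmetry} and~\ref{lemma:uniform} and the Borel--Cantelli lemma, with probability $1$ almost all levels are secure against all short adversaries.
    Choose $O_2$ such that this and Lemma~\ref{lemma:collisions} hold.
    Lemma~\ref{lemma:secure} gives $\hIOu$.
    Lemma~\ref{lemma:collisions}(ii) and the completeness of Statistical Difference give $\SZK=\P$.
    A hash function with a fixed key is a compressing oracle circuit, so Lemma~\ref{lemma:collisions}(i) refutes $\hCRH$.
\end{proof}

Combining the two theorems with relativizable results from the literature gives a more detailed picture.

\begin{corollary}\label{cor:properties}
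    \begin{enumerate}
        \item Relative to $O_1$, each polynomial-time computable, length-preserving permutation of $\Sigma^*$ is polynomial-time invertible.
        \item Relative to $O_1$, there is a disjoint $\NP$-pair that no family of polynomial-size oracle circuits separates.
        \item Public-key encryption exists relative to $O_1$, and with uniform security relative to $O_2$.
        \item Relative to $O_2$, there are no distributionally collision-resistant hash functions.
        \item Relative to $O_2$, there is no two-message single-server private information retrieval with sublinear communication, and no compact fully homomorphic encryption.
    \end{enumerate}
\end{corollary}
\begin{proof}
    (i): The bits of the inverse form a language in $\NPcoNP=\P$.

    (ii): For each level $i$, take two distinct encodings $C_0,C_1\in\cC_i$ of the zero function.
    The images of $\Obf_i(C_0,\cdot)$ and $\Obf_i(C_1,\cdot)$ are disjoint, and their unions over all levels are in $\NP$.
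    A separator would be an adversary with advantage $1$.

    (iii): This follows from $\hIO$ and $\hIOu$, respectively, by Sahai and Waters \cite{SW14}.

    (iv): By Lemma~\ref{lemma:collisions}(iii), a random collision of any circuit can be sampled in polynomial time with exponentially small error.

    (v): Compact fully homomorphic encryption gives such a retrieval protocol, and by Ishai, Kushilevitz, and Ostrovsky \cite{IKO05}, the latter implies $\hCRH$.
\end{proof}

\end{document}
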